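\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qp}{\Q_p}
\newcommand{\Qpbar}{\overline{\Q}_p}
\newcommand{\Zpbar}{\overline{\Z}_p}
\newcommand{\Fpbar}{\overline{\F}_p}
\newcommand{\cO}{\mathcal O}
\newcommand{\cC}{\mathcal C}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\fa}{\mathfrak a}
\newcommand{\p}{\mathfrak p}
\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\chibar}{\overline{\chi}}
\newcommand{\ve}{\varepsilon}
\newcommand{\vebar}{\overline{\varepsilon}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\HT}{HT}
\DeclareMathOperator{\unr}{unr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
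\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{question}[equation]{Question}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\begin{document}

\title[Lifting Jordan--H\"older filtrations]{Lifting Jordan--H\"older
filtrations of mod~$p$ Galois representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Jordan--H\"older filtration of a mod~$p$ representation
of the Galois group of a $p$-adic field lifts to characteristic zero, and that
the lifts of the graded pieces can be prescribed up to unramified twist. There
is no hypothesis on the prime, the field, the dimension or the extension
classes. We show that the corresponding deformation rings are flat complete
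intersections, and we determine exactly when there is an ordinary crystalline
lift of a given weight.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $K/\Qp$ be a finite extension. This paper concerns the problem of lifting
a reducible representation $G_K\to\GL_n(\Fpbar)$ to characteristic zero while
keeping its shape. We first recall where the problem comes from and what was
known about it (Sections~\ref{ss:two} and~\ref{ss:earlier}), and then describe
our results and their proofs (Sections~\ref{ss:results} and~\ref{ss:method}).

\subsection{The two-dimensional case}\label{ss:two}

Suppose that $\rhobar:G_{\Qp}\to\GL_2(\Fpbar)$ is an extension of $1$ by the
mod~$p$ cyclotomic character $\vebar$. By Kummer theory it has a class in
$\Qp^\times\otimes\Fpbar$. Following Serre \cite{Serre}, the class is
\emph{peu ramifi\'ee} if its valuation is zero, and \emph{tr\`es ramifi\'ee}
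otherwise. We use the same terms over any $K$, and for twists of such
extensions by a character.

In the first case $\rhobar$ has an upper-triangular crystalline lift with
Hodge--Tate weights $1,0$. In the second case it has none, but it does have
one with weights $p,0$. The diagonal characters of that lift cannot be taken
to be $\ve^p$ and $1$: there is an obstruction in $H^2$, which has to be
removed by an unramified twist. This dichotomy is the delicate point in
Serre's recipe for the weight of a modular representation.

\subsection{Higher dimensions}\label{ss:earlier}

Let $P\subset\GL_n$ be the group of block upper-triangular matrices with blocks
of sizes $n_1,\dots,n_r$. A representation together with a Jordan--H\"older
filtration can be written as
\begin{equation}\label{eq:rhobar}
\rhobar=\begin{pmatrix}\rhobar_1&\cdots&*\\&\ddots&\vdots\\&&\rhobar_r
\end{pmatrix}:G_K\to P(\Fpbar),\qquad \rhobar_i\text{ irreducible}.
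\end{equation}
Each $\rhobar_i$ is induced from a character, and so has many explicit
crystalline lifts. One is led to the following question.

\begin{question}\label{q:main}
Given lifts $\rho_i$ of the $\rhobar_i$, does $\rhobar$ have a lift to
$P(\Zpbar)$ whose diagonal blocks are unramified twists of the $\rho_i$?
\end{question}

Local lifts of this kind are the input to the construction of companion forms
by Gee--Geraghty \cite{GG}, who produce them when the $\rhobar_i$ are
characters with no cyclotomic ratio. Muller \cite{Muller} used unramified
twists to construct crystalline lifts for $n\le3$. Gee--Herzig--Liu--Savitt
\cite[\S2]{GHLS} carried out the construction in any dimension, provided that
$\rhobar$ satisfies a peu ramifi\'ee condition at every step of the filtration.
The difficulty in general is that the number of obstructions can grow
quadratically with $r$, while there are only $r$ twists.

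Emerton--Gee \cite[Thms.~6.3.2, 6.4.4]{EG} proved that every $\rhobar$ has a
crystalline lift, using their stack of $(\varphi,\Gamma)$-modules. At each step
of their induction, the lift already constructed is replaced by another point
of the same component of a crystalline deformation ring. This yields ordinary
lifts of an upper-triangular $\rhobar$ in many weights, but it does not keep
track of the given filtration, or of the lifts of graded pieces of dimension
greater than one. B\"ockle--Iyengar--Pa\v sk\=unas \cite{BIP} showed that the
unrestricted lifting ring is a flat complete intersection.
Conti--Demarche--Florence \cite{CDF} have studied lifts of flags modulo powers
of $p$, in the presence of enough roots of unity. As far as we know,
Question~\ref{q:main} has remained open.

\subsection{This paper}\label{ss:results}

We show that the answer is always yes.

\begin{thm}\label{thm:lift}
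Let $\rhobar$ be as in \eqref{eq:rhobar}, and let
$\rho_i:G_K\to\GL_{n_i}(\Zpbar)$ be any lifts of the $\rhobar_i$. Then there
are $a_1,\dots,a_r\in1+\m_{\Zpbar}$ and a lift $\rho:G_K\to P(\Zpbar)$ of
$\rhobar$ with diagonal blocks $\rho_i\otimes\unr(a_i)$.
\end{thm}

The $\rho_i$ need not be de Rham. More generally they may be defined over any
complete local ring $A$, and we prove in Theorem~\ref{thm:flat} that the ring
parameterising the lifts $\rho$ is a flat complete intersection over $A$. In
particular the deformation ring of a full flag is flat over weight space. If
$K\ne\Qp$, it is a normal domain over each component of weight space
(Corollary~\ref{cor:normal} and Example~\ref{ex:weight}); we do not address
normality for $K=\Qp$. These rings underlie Geraghty's ordinary deformation
rings \cite[\S3]{Geraghty}, whose components were studied by Thorne
\cite[\S3]{Thorne} for trivial $\rhobar$ and $[K:\Qp]>n(n-1)/2+1$.

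Now suppose that the $\rho_i$ are crystalline. We say that they are
\emph{separated} if
\[
\min\HT_\kappa(\rho_i)>\max\HT_\kappa(\rho_{i+1})
\qquad\text{for all $i<r$ and all $\kappa:K\hookrightarrow\Qpbar$.}
\]
We call an index $i<r$ \emph{critical} if $\rho_i$ and $\rho_{i+1}$ are
characters and $\rho_i\rho_{i+1}^{-1}\ve^{-1}$ is unramified with trivial
reduction.

\begin{thm}\label{thm:cris}
Suppose that the $\rho_i$ are crystalline and separated. Then every lift as in
Theorem~\ref{thm:lift} is semistable. One of them is crystalline if and only if,
for each critical $i$, the extension of $\rhobar_{i+1}$ by $\rhobar_i$ occurring
in \eqref{eq:rhobar} is peu ramifi\'ee.
\end{thm}

Thus the obstruction in Section~\ref{ss:two} is the only one, in every
dimension. To spell out the ordinary case, let $\omega_\kappa$ be the
restriction to $I_K$ of the reduction of a crystalline character with
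Hodge--Tate weight $1$ at $\kappa$ and $0$ at the other embeddings.

\begin{cor}\label{cor:ord}
Let $\rhobar$ be upper-triangular with diagonal characters
$\chibar_1,\dots,\chibar_n$, and fix integers
$h_{\kappa,1}>\dots>h_{\kappa,n}$ for each $\kappa$. Then $\rhobar$ has an
upper-triangular semistable lift whose $i$th diagonal character has
Hodge--Tate weights $(h_{\kappa,i})_\kappa$ if and only if
\begin{enumerate}
\item $\chibar_i|_{I_K}=\prod_\kappa\omega_\kappa^{h_{\kappa,i}}$ for all $i$.
\end{enumerate}
It has a crystalline lift of this form if and only if, in addition,
\begin{enumerate}\setcounter{enumi}{1}
\item the extension of $\chibar_{i+1}$ by $\chibar_i$ is peu ramifi\'ee whenever
$\chibar_i=\chibar_{i+1}\vebar$ and $h_{\kappa,i}=h_{\kappa,i+1}+1$ for all
$\kappa$.
\end{enumerate}
\end{cor}

Taking the $\rho_i$ to be the explicit lifts of Gee--Herzig--Savitt
\cite[App.~B]{GHS}, we also obtain a refinement of the theorem of Emerton--Gee
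(Corollary~\ref{cor:serre}). Its proof uses neither stacks nor
$(\varphi,\Gamma)$-modules.

\subsection{The method}\label{ss:method}

As in \cite{BIP}, obstruction theory reduces the problem to an upper bound for
the dimension of a deformation ring in characteristic $p$. We reduce further to
the case that $\rhobar$ is split. The tangent cone of the ring then satisfies
the quadratic equations $x\cup x=0$, familiar from the work of Goldman--Millson
\cite{GM}.

We bound the number of solutions of these equations over a finite field by
exponential sums. There is one sum for each linear form $\phi$ on the
obstruction space, and such forms are triangular matrices. They fall into
orbits under row and column operations, which are the orbits that appear in the
supercharacter theory of Andr\'e, Yan and Diaconis--Isaacs \cite{Andre,DI}. The
main point (Proposition~\ref{prop:rank}) is that, by Tate duality, the sum
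attached to $\phi$ saves a factor at least as large as the orbit of $\phi$.

\subsection{Notation and conventions}

We put $d=[K:\Qp]$, and write $G_K$ and $I_K$ for the absolute Galois and
inertia groups. Representations and cochains are continuous. We write $\ve$ for
the cyclotomic character, with $\HT_\kappa(\ve)=\{1\}$, and $V(1)=V\otimes\ve$.
The unramified character taking a geometric Frobenius to $a$ is $\unr(a)$.
Crystalline characters with any given labelled Hodge--Tate weights exist, and
are unique up to unramified twist \cite[Lem.~5.1.6]{GHS}.

We let $E/\Qp$ be a finite extension with ring of integers $\cO$, uniformiser
$\varpi$ and residue field $\F$. It is taken large enough that the
representations under discussion are defined over it. The category of complete
Noetherian local $\cO$-algebras with residue field $\F$ is denoted by
$\cC_\cO$. We let $N$ be the unipotent radical of $P$, and put
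\[
\nu=\dim N=\sum_{i<j}n_in_j .
\]
For a statement $\mathcal P$, the symbol $[\mathcal P]$ is $1$ if $\mathcal P$
holds and $0$ otherwise.

\section{The cup product cone}\label{sec:cone}

\subsection{The equations}\label{ss:equations}

Let $V_1,\dots,V_r$ be absolutely irreducible $\F$-representations of $G_K$,
of dimensions $n_1,\dots,n_r$. We assume that any two of them which are
isomorphic are equal. Write
\[
i\sim j\ \text{ if }V_i\cong V_j,\qquad i\to j\ \text{ if }V_i\cong V_j(1).
\]
A \emph{class} is an equivalence class for $\sim$. If $i\to j$, then $i'\to j$
if and only if $i'\sim i$, and $i\to j'$ if and only if $j'\sim j$.

Put $H_{ij}=H^1(G_K,\Hom(V_j,V_i))$. By Tate duality,
$H^2(G_K,\Hom(V_j,V_i))$ has dimension $[i\to j]$, so the Euler characteristic
formula gives
\begin{equation}\label{eq:h1}
\dim H_{ij}=dn_in_j+[i\sim j]+[i\to j].
\end{equation}
When $i\to j$ we identify this $H^2$ with $\F$, in a way that depends only on
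the classes of $i$ and $j$. For every $m$, the cup product is then a pairing
\begin{equation}\label{eq:pairing}
\langle\ ,\ \rangle:H_{im}\times H_{mj}\to\F ,
\end{equation}
and it is perfect by Tate duality.

Suppose that we are given non-zero elements $u_i\in H_{ii}$, depending only on
the class of $i$. Put
\[
X=\bigoplus_{i<j}H_{ij},\qquad S=\{(i,j):i<j,\ i\to j\}.
\]
Let $\cZ$ be the closed subscheme of the affine space $\mathbb A^r\times X$
defined by the equations
\begin{equation}\label{eq:cone}
y_i\langle u_i,x_{ij}\rangle+y_j\langle x_{ij},u_j\rangle
+\sum_{i<m<j}\langle x_{im},x_{mj}\rangle=0,\qquad (i,j)\in S.
\end{equation}
The purpose of this section is to prove the following.

\begin{prop}\label{prop:cone}
We have $\dim\cZ\le r+\dim X-\#S$.
\end{prop}

We write $q=\#\F$ for the rest of the section.

\subsection{Two-sided orbits}

Let $e_{ij}$ be the matrix units of $M_r(\F)$. Let $M$ be the span of the
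$e_{ij}$ with $(i,j)\in S$, and let $\fa$ be the span of the $e_{ij}$ with $i<j$
and $i\sim j$. Then $\fa$ is a nilpotent algebra, and $M$ is an $\fa$-bimodule.
For $\phi\in M^*$ we put $\phi_{ij}=\phi(e_{ij})$ if $(i,j)\in S$, and
$\phi_{ij}=0$ otherwise.

The \emph{orbit} of $\phi$ is the set of forms $z\mapsto\phi(gzh)$ with
$g,h\in1+\fa$. We also consider the subspaces
\[
L_\phi=\{z\mapsto\phi(az):a\in\fa\},\qquad
R_\phi=\{z\mapsto\phi(za):a\in\fa\}
\]
of $M^*$. When $M=\fa$ the next lemma is well known (see \cite{DI}), and the
usual proof applies.

\begin{lem}\label{lem:orbits}\leavevmode
\begin{enumerate}
\item The orbit of $\phi$ has $q^{\dim(L_\phi+R_\phi)}$ elements.
\item Each orbit contains a form whose matrix has at most one non-zero entry in
each row and in each column.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The left and right actions of $1+\fa$ commute, and their orbits through
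$\phi$ are $\phi+L_\phi$ and $\phi+R_\phi$. The second action permutes
transitively the orbits of the first which lie in the orbit of $\phi$. Hence
these all have $\#L_\phi$ elements, and they all meet $\phi+R_\phi$ in
$\#(L_\phi\cap R_\phi)$ elements. So there are
$\#R_\phi/\#(L_\phi\cap R_\phi)$ of them.

(2) If $i<m$ and $i\sim m$, we may add a multiple of row $i$ to row $m$. If $m<j$
and $m\sim j$, we may add a multiple of column $j$ to column $m$. In both cases
the entries that fall outside $S$ are discarded. Treat the rows from top to
bottom. If row $i$ is non-zero, let $(i,j)$ be its last non-zero entry. Use this
entry to clear the rest of row $i$, and then the entries below it in column $j$.
These operations are allowed, because non-zero entries in a common row
(resp.\ column) have equivalent column (resp.\ row) indices. They do not disturb
the rows and columns already treated.
\end{proof}

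We choose such a representative $\phi^0$ in each orbit. We write
$D(\phi)\subset S$ for the support of the representative of the orbit of $\phi$.

\subsection{The quadratic terms}

For $\phi\in M^*$ define bilinear forms on $X$ by
\[
\beta_\phi(x,x')=\sum_{(i,j)\in S}\ \sum_{i<m<j}
\phi_{ij}\langle x_{im},x'_{mj}\rangle,
\qquad B_\phi(x,x')=\beta_\phi(x,x')+\beta_\phi(x',x).
\]

\begin{lem}\label{lem:triangular}
We have $\rk B_\phi\ge\rk\beta_\phi$.
\end{lem}

\begin{proof}
Put $X_{\bullet m}=\bigoplus_{i<m}H_{im}$ and
$X_{m\bullet}=\bigoplus_{j>m}H_{mj}$, so that
$X=\bigoplus_mX_{\bullet m}=\bigoplus_mX_{m\bullet}$. Let $x\in X_{\bullet m}$
and $x'\in X_{m'\bullet}$. Then $\beta_\phi(x,x')=0$ unless $m'=m$, while
$\beta_\phi(x',x)=0$ unless $m'<m$. With respect to these two decompositions,
$\beta_\phi$ is therefore block diagonal, and $B_\phi$ is block triangular with
the same diagonal blocks. The rank of a block triangular matrix is at least the
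sum of the ranks of its diagonal blocks.
\end{proof}

\begin{prop}\label{prop:rank}
We have $\rk B_\phi\ge2\dim(L_\phi+R_\phi)$.
\end{prop}

\begin{proof}
Suppose first that $K\ne\Q_2$. For an index $m$ and a class $C$, let $t(m,C)$ be
the rank of the matrix $(\phi_{ij})$ with $i<m<j$ and $j\in C$. Choose any
$j\in C$, and put
\[
h(m,C)=\dim H_{mj},\qquad \delta(m,C)=[m\sim j]+[m\to j].
\]
The restriction of $\beta_\phi$ to $X_{\bullet m}\times X_{m\bullet}$ is the
direct sum, over the classes $C$, of the tensor product of this matrix with a
perfect pairing \eqref{eq:pairing}. Hence
\begin{equation}\label{eq:rankbeta}
\rk\beta_\phi=\sum_{m,C}h(m,C)\,t(m,C).
\end{equation}

Next, if $a=\sum_ia_ie_{im}\in\fa$, then the form $z\mapsto\phi(az)$ is supported
in row $m$, where its entries are $\sum_{i<m,\,i\sim m}a_i\phi_{ij}$ for $j>m$.
It follows that $\dim L_\phi$ is the sum of the $t(m,C)$ over the pairs $(m,C)$
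such that $m\to j$ for $j\in C$. In the same way, $\dim R_\phi$ is the sum of the
$t(m,C)$ over the pairs with $m\in C$. Thus
\begin{equation}\label{eq:LR}
\dim L_\phi+\dim R_\phi=\sum_{m,C}\delta(m,C)\,t(m,C).
\end{equation}

By \eqref{eq:h1} we have $h(m,C)\ge2\delta(m,C)$, unless $\delta(m,C)=2$ and
$d=n_m=1$. In that case $K=\Qp$ and $\vebar=1$, so $K=\Q_2$, which we have
excluded. The result now follows from \eqref{eq:rankbeta}, \eqref{eq:LR} and
Lemma~\ref{lem:triangular}.

Now suppose that $K=\Q_2$, so that the relations $\sim$ and $\to$ coincide.
Restricting $B_\phi$ to $\bigoplus_{(i,j)\in S}H_{ij}$ can only lower its rank.
This subspace is an orthogonal direct sum indexed by the classes, and $L_\phi$
and $R_\phi$ decompose in the same way. So we may assume that there is a single
class. Then $M=\fa$ and $X=\fa\otimes H$, where $h:=\dim H\ge3$. Moreover
$\beta_\phi$ is the tensor product of $(a,z)\mapsto\phi(az)$ with a perfect
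pairing on $H$.

Put $t=\dim L_\phi=\dim R_\phi$ and $s=\dim(L_\phi+R_\phi)$. Define
$f,g:X\to X^*$ by $f(x)=\beta_\phi(x,\cdot)$ and $g(x)=\beta_\phi(\cdot,x)$.
Their images are $L_\phi\otimes H^*$ and $R_\phi\otimes H^*$. As $f$ and $g$ are
transposes of one another, $\ker f\cap\ker g$ is the annihilator of
$\im f+\im g$, and so has codimension $hs$. The restriction of $f$ to
$\ker(f+g)$ has kernel $\ker f\cap\ker g$. It takes values in $\im f\cap\im g$,
which has dimension $h(2t-s)$. Therefore
\[
\rk B_\phi=\rk(f+g)\ge hs-h(2t-s)=2h(s-t).
\]
Lemma~\ref{lem:triangular} also gives $\rk B_\phi\ge ht$. Adding twice the second
inequality to the first, we get $3\rk B_\phi\ge2hs\ge6s$.
\end{proof}

\subsection{The linear terms}

For $\phi\in M^*$ and $y\in\F^r$, define $\ell_{\phi,y}\in X^*$ by
\[
\ell_{\phi,y}(x)=\sum_{(i,j)\in S}\phi_{ij}
\bigl(y_i\langle u_i,x_{ij}\rangle+y_j\langle x_{ij},u_j\rangle\bigr).
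\]
Let $W_\phi\subset X^*$ be the space of forms
$\beta_\phi(x',\cdot)+\beta_\phi(\cdot,x'')$ with $x',x''\in X$.

\begin{lem}\label{lem:linear}
There are at most $q^{r-\#D(\phi)}$ elements $y\in\F^r$ with
$\ell_{\phi,y}\in W_\phi$.
\end{lem}

\begin{proof}
If $i\to j$, then $\langle u_i,\cdot\rangle$ and $\langle\cdot,u_j\rangle$ are
non-zero forms on $H_{ij}$. A vector space is not the union of two proper
subspaces. So we can choose $w_{ij}\in H_{ij}$, depending only on the classes of
$i$ and $j$, such that
\[
b_i:=\langle u_i,w_{ij}\rangle\ne0,\qquad c_j:=\langle w_{ij},u_j\rangle\ne0.
\]
Any $b_i$ or $c_j$ not defined by this rule is taken to be $1$. Let
$\iota:M\to X$ send $e_{ij}$ to $w_{ij}$, and put $Y'=\diag(b_iy_i)$ and
$Y''=\diag(c_jy_j)$. Then
\[
\ell_{\phi,y}(\iota z)=\phi(Y'z+zY'').
\]
We also have $\beta_\phi(x',\iota z)=\phi(az)$, where $a\in\fa$ has entries
$a_{im}=\langle x'_{im},w_{mj}\rangle$ for any $j$ with $m\to j$ (and $a_{im}=0$
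if there is no such $j$). Similarly $z\mapsto\beta_\phi(\iota z,x'')$ lies in
$R_\phi$. Hence $\ell_{\phi,y}\in W_\phi$ implies that
\begin{equation}\label{eq:Y}
\bigl(z\mapsto\phi(Y'z+zY'')\bigr)\in L_\phi+R_\phi .
\end{equation}

Conjugating a diagonal matrix by an element of $1+\fa$ changes it by an element
of $\fa$. So condition \eqref{eq:Y} depends only on the orbit of $\phi$, and it
holds for the representative $\phi^0$. Every element of $L_{\phi^0}+R_{\phi^0}$
vanishes on $e_{ij}$ for $(i,j)\in D(\phi)$, since $\phi^0_{ij}$ is the only
non-zero entry in its row and column. We conclude that $b_iy_i+c_jy_j=0$ for all
$(i,j)\in D(\phi)$. These equations are linearly independent, because $i<j$ in
each of them and the indices $i$ are distinct.
\end{proof}

\subsection{The proof of Proposition~\ref{prop:cone}}

\begin{proof}
All of our data are compatible with finite extension of $\F$. By the Lang--Weil
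estimate it is therefore enough to prove that
\begin{equation}\label{eq:count}
\#\cZ(\F)\le2^{\#S}\,q^{r+\dim X-\#S}.
\end{equation}
Let $\psi$ be a non-trivial complex additive character of $\F$. By orthogonality,
\[
\#\cZ(\F)=q^{-\#S}\sum_{\phi\in M^*}\sum_{y\in\F^r}\Sigma(\phi,y),\qquad
\Sigma(\phi,y)=\sum_{x\in X}\psi\bigl(\beta_\phi(x,x)+\ell_{\phi,y}(x)\bigr).
\]

The function $\beta_\phi(x,x)$ is invariant under translation by the annihilator
of $W_\phi$. Hence $\Sigma(\phi,y)=0$ unless $\ell_{\phi,y}\in W_\phi$. In any
characteristic we also have
\[
|\Sigma(\phi,y)|^2\le\sum_{x'\in X}\Bigl|\sum_{x\in X}\psi(B_\phi(x,x'))\Bigr|
=q^{2\dim X-\rk B_\phi}.
\]
By Proposition~\ref{prop:rank} and Lemma~\ref{lem:orbits}(1), it follows that
$|\Sigma(\phi,y)|$ is at most $q^{\dim X}$ divided by the size of the orbit of
$\phi$. Using Lemma~\ref{lem:linear} we obtain
\[
\#\cZ(\F)\le q^{r+\dim X-\#S}\sum_{\phi^0}q^{-\#D(\phi^0)},
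\]
where the sum is over the chosen representatives. At most $q^{\#D}$ of these have
a given support $D\subset S$, and \eqref{eq:count} follows.
\end{proof}

\section{Deformation rings}\label{sec:rings}

Throughout this section $\rhobar:G_K\to P(\F)$ has absolutely irreducible
diagonal blocks $\rhobar_i$.

\subsection{Presentations}

For $I\subset\{1,\dots,r-1\}$, let $N_I\subset N$ be the subgroup defined by the
vanishing of the blocks $(i,i+1)$ with $i\in I$. It is normal in $P$. Let $\n_I$
be its Lie algebra over $\F$, on which $G_K$ acts through $\rhobar$. We will only
need $I\ne\varnothing$ in Section~\ref{sec:cris}.

Let $\Lambda\in\cC_\cO$, and let $\sigma:G_K\to(P/N_I)(\Lambda)$ be a lift of
$\rhobar\bmod N_I$. Consider the functor which takes a $\Lambda$-algebra $B$ in
$\cC_\cO$ to the set of lifts $G_K\to P(B)$ of $\rhobar$ that are equal to
$\sigma$ modulo $N_I$. It is represented by a quotient $R(\rhobar,\sigma)$ of the
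universal lifting $\Lambda$-algebra of $\rhobar$. The formation of this ring
commutes with change of $\Lambda$ and with finite extension of $\F$. The
following lemma is Mazur's argument \cite[\S1.6]{Mazur}.

\begin{lem}\label{lem:pres}
There is an isomorphism
$R(\rhobar,\sigma)\cong\Lambda[[x_1,\dots,x_g]]/(f_1,\dots,f_s)$ with
$g-s=(d+1)\dim N_I$.
\end{lem}

\begin{proof}
Put $R=R(\rhobar,\sigma)$. Its tangent space relative to $\Lambda$ is
$Z^1(G_K,\n_I)$, of dimension $g$ say. Choose a surjection
$Q=\Lambda[[x_1,\dots,x_g]]\to R$ which is an isomorphism on relative tangent
spaces, and let $J$ be its kernel. As $P\to P/N_I$ is smooth, the obstruction to
lifting the universal representation to $Q/\m_QJ$, compatibly with $\sigma$, lies
in $H^2(G_K,\n_I)\otimes J/\m_QJ$. It defines a linear map
\[
(J/\m_QJ)^*\to H^2(G_K,\n_I).
\]
A non-zero element of the kernel would give an ideal $J'\subset J$ with
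$J/J'\cong\F$, together with a $\Lambda$-algebra section of $Q/J'\to R$. This
section would be surjective on relative cotangent spaces, hence surjective, which
is absurd. So $J$ can be generated by $s=\dim H^2(G_K,\n_I)$ elements. The Euler
characteristic formula gives $g-s=(d+1)\dim\n_I$.
\end{proof}

When $I=\varnothing$, the homomorphism $\sigma$ is simply a tuple of lifts of the
$\rhobar_i$.

\subsection{The special fibre}

Let $\rhobar^{\,0}=\rhobar_1\oplus\dots\oplus\rhobar_r$. Our first step is a
semicontinuity statement.

\begin{lem}\label{lem:split}
Let $\Lambda=\F[[z_1,\dots,z_r]]$, and let $\sigma$ be a tuple of lifts of the
$\rhobar_i$ to $\Lambda$. Then
$\dim R(\rhobar,\sigma)\le\dim R(\rhobar^{\,0},\sigma)$.
\end{lem}

\begin{proof}
Write $(R,\m)$ and $(R_0,\m_0)$ for the two rings, and $\rho$, $\rho^0$ for their
universal representations. Multiplying the block $(i,j)$ by $t^{j-i}$ is an
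endomorphism of the ring of block upper-triangular matrices. Applied to $\rho$,
it gives a lift of $\rhobar^{\,0}$ to $R[[t]]$ with diagonal $\sigma$. We obtain
a local homomorphism of $\Lambda$-algebras $\lambda:R_0\to R[[t]]$.

Choose a finite set $\Gamma\subset G_K$ such that the $z_i$ and the entries of
the off-diagonal blocks of the $\rho(\gamma)$, $\gamma\in\Gamma$, generate the
$\F$-algebra $R/\m^2$. Introduce one variable for each of these generators. Give
$z_i$ weight $0$, and give an entry of the block $(i,j)$ weight $j-i$. For
$e\ge1$ let $\mathcal P_e$ be the space of polynomials of degree less than $e$ in
these variables. Evaluation at $\rho$ and at $\rho^0$ gives linear maps
\[
\mathcal P_e\to R/\m^e,\qquad\mathcal P_e\to R_0/\m_0^{re},
\]
the first of which is surjective.

Suppose that $f$ is in the kernel of the second map. Write $f=\sum_wf_w$, with
$f_w$ of weight $w\le(r-1)e$. Then
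\[
\sum_wt^wf_w(\rho)=\lambda(f(\rho^0))\in(\m,t)^{re}.
\]
Hence $f_w(\rho)\in\m^{re-w}\subset\m^e$ for every $w$, and $f$ is in the kernel
of the first map. This shows that $\dim_\F R/\m^e\le\dim_\F R_0/\m_0^{re}$ for all
$e$. Now compare the degrees of the Hilbert--Samuel polynomials.
\end{proof}

\begin{prop}\label{prop:dim}
Let $\Lambda=\F[[y_1,\dots,y_r]]$ and $\sigma=(\rhobar_i\otimes\unr(1+y_i))_i$.
Then
\[
\dim R(\rhobar,\sigma)\le r+(d+1)\nu .
\]
\end{prop}

\begin{proof}
We first change the parameters, because unramified twisting is trivial to first
order if $p\mid n_i$. After enlarging $\F$ we can write
$\rhobar_i\cong\Ind_{G_{K_i}}^{G_K}\psi_i$, where $K_i/K$ is unramified of degree
$n_i$ and $\psi_i$ is a character. Put
\[
\theta_i=\Ind_{G_{K_i}}^{G_K}\bigl(\psi_i\cdot\unr(1+z_i)\bigr),
\]
a lift of $\rhobar_i$ to $\F[[z_i]]$. After conjugating $\rhobar$ by a block
diagonal matrix, we may assume that isomorphic $\rhobar_i$ are equal, and that the
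corresponding $\theta_i$ are given by the same formulae.

By the projection formula, $\rhobar_i\otimes\unr(1+y_i)$ is isomorphic to the base
change of $\theta_i$ along the finite map $z_i\mapsto(1+y_i)^{n_i}-1$. So
$R(\rhobar,\sigma)$ is finite over $R(\rhobar,\theta)$, where
$\theta=(\theta_i)_i$. By Lemma~\ref{lem:split} it now suffices to bound the
dimension of $R_0=R(\rhobar^{\,0},\theta)$.

We use the notation of Section~\ref{ss:equations} with $V_i=\rhobar_i$. Let
$u_i\in H_{ii}$ be the class of $\theta_i\bmod z_i^2$. It is non-zero, because the
restriction of $\theta_i\bmod z_i^2$ to $G_{K_i}$ is not semisimple as an
$\F$-representation, whereas that of $\rhobar_i$ is. The tangent space of $R_0$ is
\[
T=\F^r\oplus\bigoplus_{i<j}Z^1(G_K,\Hom(V_j,V_i)).
\]
The tangent cone $\Spec\gr R_0$ is a closed subscheme of $T$ of dimension
$\dim R_0$. We claim that the natural linear map $\pi:T\to\mathbb A^r\times X$
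takes its $\Fpbar$-points into $\cZ$.

To see this, reduce the universal representation modulo $\m_0^3$, and choose a
linear splitting $\m_0/\m_0^3\cong\gr^1R_0\oplus\gr^2R_0$. Write the result as
$(1+c_1+c_2)\rhobar^{\,0}$, where $c_k$ is a cochain with values in
$M_n(\F)\otimes\gr^kR_0$. The condition that this be a homomorphism says that $c_1$
is a cocycle and that
\[
c_2(\gamma\gamma')-c_2(\gamma)-\gamma\,c_2(\gamma')
=c_1(\gamma)\cdot\gamma\,c_1(\gamma').
\]
A point of the tangent cone is a homomorphism $\gr R_0\to\Fpbar$. Applying it to
this identity, we see that the corresponding cocycle has trivial cup square in
$H^2$. The class of this cocycle has diagonal blocks $z_iu_i$ and off-diagonal
blocks $x_{ij}$, where $(z,x)$ is the image of the point under $\pi$. For
$(i,j)\in S$, the vanishing of the block $(i,j)$ of the cup square is exactly
equation \eqref{eq:cone} at $(z,x)$. This proves the claim.

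The kernel of $\pi$ consists of coboundaries, and has dimension
$\sum_{i<j}(n_in_j-[i\sim j])$. By \eqref{eq:h1} we have
$\dim X-\#S=d\nu+\sum_{i<j}[i\sim j]$. Proposition~\ref{prop:cone} therefore gives
\[
\dim R_0\le\dim\cZ+\dim\ker\pi\le r+(d+1)\nu.\qedhere
\]
\end{proof}

\subsection{The main result}

Let $A\in\cC_\cO$, and let $\rho_i:G_K\to\GL_{n_i}(A)$ be lifts of the
$\rhobar_i$. Put $\Lambda=A[[y_1,\dots,y_r]]$ and
\[
R_A=R\bigl(\rhobar,(\rho_i\otimes\unr(1+y_i))_i\bigr).
\]

\begin{thm}\label{thm:flat}
The ring $R_A$ is flat over $A$, of relative dimension $r+(d+1)\nu$. It is the
quotient of a power series ring over $A$ by a regular sequence.
\end{thm}

\begin{proof}
By Lemma~\ref{lem:pres} we have $R_A=A[[y,x]]/(f_1,\dots,f_s)$, where the number of
variables is $s+r+(d+1)\nu$. By Proposition~\ref{prop:dim}, the ring $R_A/\m_AR_A$
has dimension at most $r+(d+1)\nu$. So the images of $f_1,\dots,f_s$ form a regular
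sequence in the regular local ring $\F[[y,x]]$. It follows that $f_1,\dots,f_s$ is
a regular sequence and that the quotient is flat over $A$
\cite[Cor.\ to Thm.~22.5]{Matsumura}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lift}]
Take $A=\cO$. By flatness $R_\cO[1/p]$ is non-zero. The residue field at any of its
maximal ideals is a finite extension of $E$, so we obtain a local homomorphism
$R_\cO\to\Zpbar$. This gives the required lift.
\end{proof}

\begin{cor}\label{cor:normal}
Suppose that $A$ is regular and that the $\rho_i$ are characters. For $i<j$ let
$J_{ij}\subset A$ be the ideal generated by the elements
$\rho_i(\gamma)-\ve(\gamma)\rho_j(\gamma)$ with $\gamma\in I_K$. If no $J_{ij}$ is
contained in a prime of height at most one, then $R_A$ is a normal domain.
\end{cor}

\begin{proof}
The ring $R_A$ is local and Cohen--Macaulay. So it is enough to show that it is
regular at each prime $\p$ of height at most one. By flatness $\p\cap A$ has height
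at most one, so each $J_{ij}$ has non-zero image in the domain $B=R_A/\p$.

Let $\n_B$ be the Lie algebra of $N$ over $B$, with the action of $G_K$ given by the
universal representation. It is filtered by the modules $B(\chi)$, where $\chi$ is
an unramified twist of some $\rho_i\rho_j^{-1}$ with $i<j$. By Tate duality
$H^2(G_K,B(\chi))$ is the module of coinvariants of $B(\chi\ve^{-1})$, which is
killed by $J_{ij}$. Thus $H^2(G_K,\n_B)$ is a torsion $B$-module.

The cohomology of $\n_B$ is computed by a perfect complex, compatibly with reduction
modulo $\m_B$ \cite[Ch.~4]{Nekovar}. The Euler characteristic formula therefore shows
that $Z^1(G_K,\n_B)$ has rank $(d+1)\nu=g-s$. This module is also the module of
continuous $\Lambda$-derivations $R_A\to B$, that is, the kernel of the Jacobian
matrix $(\partial f_a/\partial x_b):B^g\to B^s$. So the Jacobian has rank $s$ at $\p$.
As $\Lambda[[x]]$ is regular, $R_A$ is regular at $\p$.
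\end{proof}

\begin{ex}\label{ex:weight}
Let $U$ be the maximal pro-$p$ quotient of $\cO_K^\times$, and assume that $E$
contains as many $p$-power roots of unity as $K$ does. The weight space
$\cO[[U^n]]$ carries universal characters $\rho_i$, defined by class field theory
and a choice of uniformiser. The quotient $A$ of $\cO[[U^n]]$ by a minimal prime is
a power series ring over $\cO$ in $nd$ variables. Every prime of $A$ or of $A/\varpi$
containing $J_{ij}$ has height at least $d$. Hence if $K\ne\Qp$, both $R_A$ and
$R_A/\varpi$ are normal domains.
\end{ex}

\section{Crystalline lifts}\label{sec:cris}

\subsection{Separated weights}

We begin by recalling some standard consequences of the results of Bloch--Kato
\cite[\S3]{BK}.

\begin{lem}\label{lem:separated}
Let $\rho:G_K\to P(E)$ have separated crystalline diagonal blocks $W_1,\dots,W_r$.
Let $W_{i,i+1}$ be the subquotient which is an extension of $W_{i+1}$ by $W_i$.
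\begin{enumerate}
\item The representation $\rho$ is semistable.
\item It is crystalline if and only if each $W_{i,i+1}$ is crystalline.
\item If $\Hom_{G_K}(W_i,W_{i+1}(1))=0$, then $W_{i,i+1}$ is crystalline.
\end{enumerate}
\end{lem}

\begin{proof}
Let $W$ be de Rham with all Hodge--Tate weights at least $1$. The weights of $W^*(1)$
are at most $0$, so $H^1_e(G_K,W^*(1))=0$. By duality $H^1_g(G_K,W)=H^1(G_K,W)$. A
de Rham extension of semistable representations is semistable \cite[\S6]{Berger}, so
(1) follows by induction on $r$. We also have
$\dim H^1_f(G_K,W)=\dim H^0(G_K,W)+d\dim W$. Hence $H^1_f(G_K,W)=H^1(G_K,W)$ when
$H^2(G_K,W)=0$, and (3) follows by Tate duality.

For (2), let $m_i$ and $M_i$ be the averages over $\kappa$ of $\min\HT_\kappa(W_i)$
and $\max\HT_\kappa(W_i)$ respectively. The slopes of $\varphi$ on
$D_i=D_{\mathrm{cris}}(W_i)$ lie in $[-M_i,-m_i]$; to see this, twist by crystalline
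characters to make the weights all non-negative, or all non-positive. Since
$m_i\ge M_j+(j-i)$ for $i<j$, these intervals are disjoint, and
$D_{\mathrm{st}}(\rho)=\bigoplus_iD_i$ as a $\varphi$-module. The monodromy operator
preserves the filtration, is zero on its graded pieces, and lowers slopes by $1$. So
its only possible non-zero components are maps $D_{i+1}\to D_i$. These are the
monodromy operators of the $W_{i,i+1}$.
\end{proof}

\subsection{Peu ramifi\'ee classes}

For $B\in\cC_\cO$ and $t\in\m_B$, put $B_t=B(\ve\unr(1+t))$. We define
\[
v:H^1(G_K,B_t)\to H^1(I_K,B(1))\to B
\]
by restriction, followed by Kummer theory and the valuation of the maximal unramified
extension of $K$. (Do this for Artinian $B$, and pass to the limit.) The map $v$
commutes with change of $B$. A class coming from $G_K$ is fixed by Frobenius, so
\begin{equation}\label{eq:tv}
t\,v=0 .
\end{equation}
If $t=0$ and $B=\F$, the kernel of $v$ consists of the peu ramifi\'ee classes. If $t=0$
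and $B=\cO$, it consists of the crystalline classes \cite[Ex.~3.9]{BK}.

Now let $\cO'$ be the ring of integers of a finite extension of $E$, and let
$t\in\m_{\cO'}$. If $t\ne0$, then $v=0$ by \eqref{eq:tv}, and every class is
crystalline by Lemma~\ref{lem:separated}(3). So for every $t$,
\begin{equation}\label{eq:criterion}
c\in H^1(G_K,\cO'_t)\text{ is crystalline}\iff v(c)=0 .
\end{equation}
In particular the reduction of a crystalline class is peu ramifi\'ee.

\begin{lem}\label{lem:peu}
Let $B=\cO[[t]]$. There are cocycles $\zeta_1,\dots,\zeta_{d+1}\in Z^1(G_K,B_t)$ with
$v(\zeta_m)=0$, whose reductions form a basis of the space of cocycles in
$Z^1(G_K,\F(1))$ with peu ramifi\'ee class.
\end{lem}

\begin{proof}
The space $Z^1(G_K,\F(1))$ has dimension $d+2$, so the subspace in question has
dimension $d+1$. By \eqref{eq:tv}, the map $v$ vanishes on $H^1(G_K,B_t)$. Coboundaries
lift, so it remains to show that every peu ramifi\'ee class lifts to $H^1(G_K,B_t)$.

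By Tate duality $H^2(G_K,B_t)\cong B/t=\cO$. Multiplication by $t$ therefore gives an
exact sequence
\[
H^1(G_K,B_t)\to H^1(G_K,\cO(1))\to\cO .
\]
The cokernel of the first map embeds in $\cO$, and it surjects onto $\cO$ by means of
$v$. This surjection must be an isomorphism. So the image of the first map is the
kernel of $v$, which is spanned by the classes of units of $K$. This kernel surjects
onto the peu ramifi\'ee classes.
\end{proof}

\subsection{The proof of Theorem~\ref{thm:cris}}

\begin{proof}
Semistability is Lemma~\ref{lem:separated}(1), and the necessity of the peu ramifi\'ee
condition follows from \eqref{eq:criterion}. Assume that this condition holds, and let
$I$ be the set of critical indices. Put
\[
\Lambda'=\cO[[y_1,\dots,y_r]][[w_{i,m}:i\in I,\ 1\le m\le d+1]],
\qquad\rho'_i=\rho_i\otimes\unr(1+y_i).
\]

For $i\in I$ we have $\rho'_i/\rho'_{i+1}=\ve\unr(1+t_i)$ for some $t_i$ in the maximal
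ideal of $\cO[[y_1,\dots,y_r]]$. Let $\zeta_{i,m}$ be the base change of the cocycle
$\zeta_m$ of Lemma~\ref{lem:peu} along $t\mapsto t_i$. By hypothesis there are
$b_{i,m}\in\cO$ such that
\[
\rho'_{i+1}\cdot\sum_m(b_{i,m}+w_{i,m})\,\zeta_{i,m}
\]
lifts the block $(i,i+1)$ of $\rhobar$. These blocks and the $\rho'_i$ define a
homomorphism $\sigma':G_K\to(P/N_I)(\Lambda')$. Put $R'=R(\rhobar,\sigma')$.

The natural map $R_\cO\to R'$ is surjective. Indeed, $R'$ is topologically generated
over $\cO$ by the $y_i$, the $w_{i,m}$ and the entries of its universal representation.
The reductions of $\zeta_1,\dots,\zeta_{d+1}$ are linearly independent functions on
$G_K$. So modulo $(\varpi,y_1,\dots,y_r)+\m_{R'}^2$, each $w_{i,m}$ is a linear
combination of $1$ and of these entries.

Proposition~\ref{prop:dim} now gives $\dim R'/\varpi\le r+(d+1)\nu$. On the other hand
$\dim N_I=\nu-\#I$. By Lemma~\ref{lem:pres}, the ring $R'$ therefore has a presentation
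over $\cO$ in which the number of variables exceeds the number of relations by
\[
r+(d+1)\#I+(d+1)(\nu-\#I)=r+(d+1)\nu .
\]
As in the proof of Theorem~\ref{thm:flat}, it follows that $R'$ is flat over $\cO$. Let
$\rho$ be the lift given by a $\Zpbar$-point of $R'$. We check the condition of
Lemma~\ref{lem:separated}(2).

If $i\in I$, then $W_{i,i+1}$ is crystalline by \eqref{eq:criterion}, because
$v(\zeta_m)=0$. If $i\notin I$, we claim that Lemma~\ref{lem:separated}(3) applies.
Otherwise $W_i\cong W_{i+1}(1)$, as both sides are irreducible. Since the weights are
separated, each $\HT_\kappa(W_i)$ then consists of a single integer with some
multiplicity. So $W_i$ is the twist of an irreducible unramified representation by a
crystalline character, and is itself a character. This means that $i$ is critical, a
contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ord}]
Condition (1) says exactly that $\chibar_i$ has a crystalline lift $\rho_i$ with weights
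$(h_{\kappa,i})_\kappa$. Semistable characters are crystalline, and any two such lifts
differ by an unramified character with trivial reduction. The $\rho_i$ are separated,
and the critical indices are those appearing in (2). So the result follows from
Theorems~\ref{thm:lift} and~\ref{thm:cris}.
\end{proof}

\subsection{Serre weights}

Let $k$ be the residue field of $K$, and put $f=[k:\F_p]$. For each embedding
$\tau:k\hookrightarrow\Fpbar$, fix an embedding $\kappa_\tau$ of $K$ lifting it. Say
that an $n$-dimensional crystalline representation is \emph{restricted} if its
consecutive Hodge--Tate weights at each $\kappa_\tau$ differ by elements of $[1,p]$, and
its weights at all other embeddings are $0,1,\dots,n-1$. In the terminology of
\cite[\S3.3]{GHS}, its Hodge type is then a lift of a Serre weight.

\begin{cor}\label{cor:serre}
Every $\rhobar$ as in \eqref{eq:rhobar} has a restricted crystalline lift to
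$P(\Zpbar)$ whose diagonal blocks are induced from crystalline characters of unramified
extensions of $K$.
\end{cor}

\begin{proof}
For $r=1$ this is established by Gee--Herzig--Savitt in the proof of
\cite[Thm.~B.1.1]{GHS}. In general we follow their twisting argument, and choose
$\rho_r,\rho_{r-1},\dots,\rho_1$ in turn. Let $\rho_r$ be a restricted induced lift of
$\rhobar_r$. For $i<r$, put $e=n_{i+1}+\dots+n_r$. Take a restricted induced lift of
$\rhobar_i\otimes\vebar^{-e}$, and twist it by $\ve^e$.

We then twist by a crystalline character with trivial reduction, whose weights vanish
away from the $\kappa_\tau$. The weights of such characters form a subgroup of $\Z^f$
with quotient $\Z/(p^f-1)\Z$. By base $p$ expansion, the elements of $[1,p]^f$ other
than $(1,\dots,1)$ represent all classes in this quotient. So we may arrange that the
integers
\[
\min\HT_{\kappa_\tau}(\rho_i)-\max\HT_{\kappa_\tau}(\rho_{i+1})
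\]
lie in $[1,p]$ and are not all equal to $1$. The resulting $\rho_i$ are separated, their
direct sum is restricted, and no index is critical. Now apply Theorem~\ref{thm:cris}.
\end{proof}

\begin{rem}
The crystalline lifts in Corollaries~\ref{cor:ord} and~\ref{cor:serre} become
upper-triangular over an unramified extension of $K$. They are therefore potentially
diagonalisable \cite[Lem.~1.4.3]{BLGGT}, which is the local hypothesis at $p$ in the
change of weight theorem \cite[Thm.~4.4.1]{BLGGT}.
\end{rem}

\begin{thebibliography}{BLGGT14}

\bibitem[And95]{Andre}
C.~A.~M. Andr\'e, \emph{Basic characters of the unitriangular group},
J. Algebra \textbf{175} (1995), 287--319.

\bibitem[BLGGT14]{BLGGT}
T.~Barnet-Lamb, T.~Gee, D.~Geraghty and R.~Taylor, \emph{Potential automorphy and
change of weight}, Ann. of Math. \textbf{179} (2014), 501--609.

\bibitem[Ber02]{Berger}
L.~Berger, \emph{Repr\'esentations $p$-adiques et \'equations diff\'erentielles},
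Invent. Math. \textbf{148} (2002), 219--284.

\bibitem[BK90]{BK}
S.~Bloch and K.~Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The
Grothendieck Festschrift, Vol.~I, Birkh\"auser, 1990, 333--400.

\bibitem[BIP23]{BIP}
G.~B\"ockle, A.~Iyengar and V.~Pa\v sk\=unas, \emph{On local Galois deformation rings},
Forum Math. Pi \textbf{11} (2023), e30.

\bibitem[CDF24]{CDF}
A.~Conti, C.~Demarche and M.~Florence, \emph{Lifting Galois representations via Kummer
flags}, preprint, 2024.

\bibitem[DI08]{DI}
P.~Diaconis and I.~M. Isaacs, \emph{Supercharacters and superclasses for algebra
groups}, Trans. Amer. Math. Soc. \textbf{360} (2008), 2359--2392.

\bibitem[EG23]{EG}
M.~Emerton and T.~Gee, \emph{Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the
existence of crystalline lifts}, Ann. of Math. Stud., vol.~215, Princeton Univ. Press,
2023.

\bibitem[GG12]{GG}
T.~Gee and D.~Geraghty, \emph{Companion forms for unitary and symplectic groups}, Duke
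Math. J. \textbf{161} (2012), 247--303.

\bibitem[GHLS17]{GHLS}
T.~Gee, F.~Herzig, T.~Liu and D.~Savitt, \emph{Potentially crystalline lifts of certain
prescribed types}, Doc. Math. \textbf{22} (2017), 397--422.

\bibitem[GHS18]{GHS}
T.~Gee, F.~Herzig and D.~Savitt, \emph{General Serre weight conjectures}, J. Eur. Math.
Soc. \textbf{20} (2018), 2859--2949.

\bibitem[Ger19]{Geraghty}
D.~Geraghty, \emph{Modularity lifting theorems for ordinary Galois representations},
Math. Ann. \textbf{373} (2019), 1341--1427.

\bibitem[GM88]{GM}
W.~M. Goldman and J.~J. Millson, \emph{The deformation theory of representations of
fundamental groups of compact K\"ahler manifolds}, Publ. Math. IH\'ES \textbf{67} (1988),
43--96.

\bibitem[Mat89]{Matsumura}
H.~Matsumura, \emph{Commutative ring theory}, Cambridge Univ. Press, 1989.

\bibitem[Maz89]{Mazur}
B.~Mazur, \emph{Deforming Galois representations}, Galois groups over $\Q$, MSRI Publ.,
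vol.~16, Springer, 1989, 385--437.

\bibitem[Mul13]{Muller}
A.~Muller, \emph{Rel\`evements cristallins de repr\'esentations galoisiennes}, Ph.D.
thesis, Universit\'e de Strasbourg, 2013.

\bibitem[Nek06]{Nekovar}
J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem[Ser87]{Serre}
J.-P. Serre, \emph{Sur les repr\'esentations modulaires de degr\'e $2$ de
$\mathrm{Gal}(\overline{\Q}/\Q)$}, Duke Math. J. \textbf{54} (1987), 179--230.

\bibitem[Tho15]{Thorne}
J.~A. Thorne, \emph{Automorphy lifting for residually reducible $l$-adic Galois
representations}, J. Amer. Math. Soc. \textbf{28} (2015), 785--870.

\end{thebibliography}

\end{document}
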